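\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\hfill$\Box$}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Phase separation in three dimensions: \\ a universal bound on the curvature of the equilibrium crystal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The cube-root law for the local deviation of a planar droplet rests on control of the curvature of the Wulff shape. In three dimensions, the crystal has facets, and such control has been available only for solvable models and in perturbative regimes. We consider interfaces given by integer-valued height functions on $\Z^2$. For every finite-range model with bounded gradients that satisfies the FKG lattice condition term by term, we prove that the surface tension $\sigma$ obeys the Monge--Amp\`ere inequality $\det D^2\sigma \geq c$. The constant depends only on the range and the gradient bound, and not on the potential or the temperature. For convex pair potentials with unbounded gradients, among them the solid-on-solid and discrete Gaussian models, we prove a form of this inequality with a logarithmic loss.

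With bounded gradients, it follows that the Gauss curvature of the equilibrium crystal is universally bounded, and that $\sigma$ is strictly convex with an explicit modulus. We also obtain, at every facet and every temperature, the repulsion half of the Pokrovsky--Talapov law: the interaction energy of steps is at least cubic in their density. The method is to fold the difference of two surfaces on a torus. This yields an exact inequality between partition functions, which expresses the fact that disjoint non-contractible curves are parallel.
\end{abstract}

\subsection*{Glossary of notation}
\begin{tabular}{lll}
$U$, $R$, $K$ & the local energy, its range, the gradient bound & Definition \ref{defmodel}\\
$\cN$ & the open set of admissible slopes & Definition \ref{defmodel}\\
$\Lambda$, $|\Lambda|$, $\Lambda^*$ & a period lattice, its index, its dual & Definition \ref{defsigma}\\
$Z_\Lambda(s)$, $f_\Lambda(s)$ & partition function and free energy at slope $s$ & Definition \ref{defsigma}\\
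$\sigma$, $F$ & the surface tension and the crystal profile & Definition \ref{defsigma}\\
$W$, $T$, $\rho$ & a facet, its step tension and step stiffness & Definition \ref{defstep}\\
$G$ & the step interaction energy & Definition \ref{defstep}\\
$S$, $\gamma$ & the sum and the wrapped difference of two surfaces & Section \ref{secfold}\\
$a$, $\eps$ & the folded difference and its signs & Section \ref{secfold}
\end{tabular}

\section{Introduction}
A droplet of one phase immersed in another assumes, at large scales, the Wulff shape. Its finer geometry is decided by a contest between thermal fluctuation and the curvature of that shape. Hammond \cite{H1,H2} analysed this contest for the planar random cluster model. He showed that a droplet of area $n^2$ strays from its convex hull by order $n^{1/3}(\log n)^{2/3}$, and he asked how this behaviour is related to the Kardar--Parisi--Zhang class. The geometric input to his work is the theorem of Campanino, Ioffe and Velenik \cite{CIV} that the planar Wulff shape is analytic and strictly convex at every subcritical parameter.

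In three dimensions this input is missing. Below the roughening temperature, the crystal has flat facets. Each facet is surrounded by terraces, whose boundaries resemble nested planar droplets and are called steps. The Pokrovsky--Talapov law \cite{GM,PT} predicts that steps of density $t$ repel with an energy of order $t^3$ per unit area, so that the crystal leaves its facet with exponent $3/2$. In particular, one principal curvature diverges at the facet edge while the other vanishes. No bound on the individual curvatures can therefore hold. We prove that their product is bounded, at all temperatures and for a wide class of effective interface models, and we deduce the cubic lower bound on step repulsion.

We begin with the definitions. The inverse temperature is absorbed into the energy throughout.

\begin{definition}\label{defmodel}
Let $R \geq 1$ and $B = \{0,\ldots,R\}^2$. A local energy is a function $U:\Z^B \to [0,\infty]$ with the following properties.
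\begin{itemize}
\item It is a function of gradients: $U(\phi + 1) = U(\phi)$.
\item It is submodular: $U(\phi \vee \phi') + U(\phi \wedge \phi') \leq U(\phi) + U(\phi')$.
\item There are a set $\mathcal R \subseteq B - B$, containing $e_1$ and $e_2$, and closed real intervals $I_r$, $r \in \mathcal R$, with integer or infinite endpoints, such that $U(\phi) < \infty$ precisely when $\phi(x+r) - \phi(x) \in I_r$ for all $r \in \mathcal R$ and $x, x+r \in B$.
\end{itemize}
The formal energy of $\phi:\Z^2 \to \Z$ is $\sum_x U(\phi|_{x+B})$. We write $\cN$ for the interior of $\{ s \in \R^2: s \cdot r \in I_r \text{ for all } r \in \mathcal R \}$, and we assume that $\cN \neq \emptyset$.

The model is {\em $K$-Lipschitz} if $I_{e_1}$ and $I_{e_2}$ have length at most $K$. It is a {\em convex pair model} if its energy has the form
$$\sum_x \sum_{r \in \mathcal R} V_r\big(\phi(x+r) - \phi(x)\big),$$
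where each $V_r:\Z \to [0,\infty]$ is convex, and $V_{e_1}(t)$ and $V_{e_2}(t)$ tend to infinity with $|t|$.
\end{definition}

Lipschitz models include the restricted solid-on-solid models, integer Lipschitz functions, lozenge tilings, and the six-vertex model with $c \geq \max\{a,b\}$. They may have crossing bonds and many-body terms. Convex pair models include the solid-on-solid model $V(t) = \beta|t|$ and the discrete Gaussian model $V(t) = \beta t^2$. The former is the limit of the three-dimensional Ising interface as the vertical coupling tends to infinity.

\begin{definition}\label{defsigma}
A sublattice $\Lambda \subseteq \Z^2$ is {\em dyadic} if its index $|\Lambda|$ is a power of two. Set $\Lambda^* = \{ s \in \R^2: s \cdot \lambda \in \Z \text{ for all } \lambda \in \Lambda \}$. A function $\phi:\Z^2 \to \Z$ has {\em slope} $s \in \Lambda^*$ if $\phi(x+\lambda) = \phi(x) + s\cdot \lambda$ for all $x \in \Z^2$ and $\lambda \in \Lambda$. Let
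$$
Z_\Lambda(s) = \sum_\phi \exp\Big\{ - \sum_{x \in \Z^2/\Lambda} U(\phi|_{x+B}) \Big\}, \qquad f_\Lambda(s) = - |\Lambda|^{-1} \log Z_\Lambda(s),
$$
the sum being over $\phi$ of slope $s$ with $\phi(0) = 0$. The {\em surface tension} is
$$\sigma(s) = \lim_{j \to \infty} f_{2^j\Z^2}(s)$$
for $s \in \cN$ with dyadic rational coordinates. The {\em crystal profile} is $F(E) = \sup_{s \in \cN} ( E \cdot s - \sigma(s) )$, $E \in \R^2$.
\end{definition}

We will verify that the limit exists and extends to a continuous convex function on $\cN$. In Andreev's form \cite{An} of the Wulff construction, the surface of the equilibrium crystal is the graph of $F$, up to reflection and dilation. We write $|A|$ for the area of $A \subseteq \R^2$, and $\partial\sigma$ and $\partial F$ for subdifferentials.

Our principal result is the following.

\begin{theorem}\label{thmma}
Consider a $K$-Lipschitz model of range $R$, and set
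$$c_* = \frac{\log 2}{512\, K^2R^2}.$$
For every parallelogram $P \subset \cN$ with centre $s$, and every affine function $\ell$,
\begin{equation}\label{eqpar}
\max_P (\sigma - \ell) - (\sigma - \ell)(s) \geq c_* |P|.
\end{equation}
Consequently, $\det D^2 \sigma \geq 16 c_*^2$ wherever $\sigma$ has a second-order expansion, and $|\partial \sigma(A)| \geq 16 c_*^2 |A|$ for each Borel set $A \subseteq \cN$.
\end{theorem}

When gradients are unbounded, we lose a logarithm.

\begin{theorem}\label{thmsos}
Consider a convex pair model and a compact convex set $\cK \subset \cN$. There exists $c > 0$ such that, for every parallelogram $P \subseteq \cK$ with centre $s$ and area at most $1/2$, and every affine $\ell$,
$$
\max_P (\sigma - \ell) - (\sigma - \ell)(s) \geq \frac{c\, |P|}{(\log |P|)^2}.
$$
\end{theorem}

The first consequence concerns the crystal as a whole.

\begin{cor}\label{corgauss}
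In a $K$-Lipschitz model, $|\partial F(A)| \leq (16c_*^2)^{-1} |A|$ for each Borel set $A \subseteq \R^2$. Thus the Gauss curvature of the crystal, as a measure, has density at most $(16c_*^2)^{-1}$. Moreover, the part of the crystal that lies in no facet has projected area at least $16c_*^2|\cN|$.
\end{cor}

The second concerns the vicinity of a facet.

\begin{definition}\label{defstep}
Fix $s \in \cN$. The facet of slope $s$ projects onto the convex set $W = \partial\sigma(s)$, which may be degenerate. The {\em step tension} is $T(u) = \max_{E \in W} E \cdot u$, the derivative of $\sigma$ at $s$ in the direction $u$. The {\em step interaction energy} is
$$
G(u) = \sigma(s+u) - \sigma(s) - T(u) \geq 0.
$$
For almost every unit vector $\theta$, the convex function $y \mapsto T(\theta + y\theta^\perp)$ has a second-order expansion at $0$. We write $\rho(\theta)$ for its second derivative there. This is the {\em step stiffness}, or the radius of curvature of $\partial W$.
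\end{definition}

\begin{cor}\label{corpt}
Set $L(t) = 1$ for a Lipschitz model, and $L(t) = (\log t)^2$ for any other convex pair model. For each $s \in \cN$, there exists $c > 0$ such that
\begin{equation}\label{eqptmax}
\max_{|u| \leq t} G(u) \geq \frac{c\, t^3}{({\rm per}(W) + t)\, L(t)^2} \qquad \text{for all small $t > 0$,}
\end{equation}
where ${\rm per}(W)$ is the perimeter of $W$, and such that, for almost every $\theta$,
\begin{equation}\label{eqptae}
\limsup_{t \downarrow 0} \frac{G(t\theta) L(t)^2}{t^3} \geq \frac{c}{\rho(\theta)} \in (0,\infty].
\end{equation}
For Lipschitz models, $c$ depends only on $K$ and $R$.
\end{cor}

For non-crossing steps without further interaction, Akutsu, Akutsu and Yamamoto \cite{AAY} predicted that $G(t\theta) \sim \pi^2t^3/(6\rho(\theta))$. So (\ref{eqptae}) has both the expected exponent and the expected dependence on the stiffness.

The third consequence quantifies strict convexity.

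\begin{cor}\label{corstrict}
In a Lipschitz model, let $\cK \subset \cN$ be compact and convex. There exists $C < \infty$ such that, for distinct $s,s' \in \cK$,
$$
\sigma(s) + \sigma(s') - 2\sigma\big(\tfrac{s+s'}{2}\big) \geq \exp\big\{ - C |s-s'|^{-2} \big\}.
$$
\end{cor}

\subsubsection{Earlier work}
Sheffield \cite{Sh} proved that $\sigma$ is strictly convex for nearest-neighbour convex potentials. Lammers and Tassy \cite{LT} extended this to monotone Lipschitz models. Both arguments proceed by contradiction in infinite volume and give no modulus. For real-valued heights with uniformly convex potentials, $\sigma$ is uniformly convex \cite{DGI}.

For integer heights, quantitative information has come from exact solution or perturbation. For dimer models, $\det D^2\sigma = \pi^2$ at all slopes without a facet \cite{KOS,KO}. This shows that the right-hand side of (\ref{eqpar}) has the correct order, and the cubic law for lozenge tilings shows the same for Corollary \ref{corpt}. The six-vertex free energy has been studied by the Bethe ansatz \cite{DKKMT}. Miracle-Sol\'e \cite{MS} identified the step tension of the Ising model at low temperature. Most recently, Laslier and Lubetzky \cite{LL1,LL2} have treated tilted solid-on-solid and Ising interfaces at low temperature, by comparison with weakly interacting dimers. We know of no earlier lower bound on the curvature of $\sigma$, or on step repulsion, for a general integer height model at a general temperature.

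\subsubsection{Facet edges and the cube-root scale}
The following heuristic connects Corollary \ref{corpt} with \cite{H1}. If $G$ is cubic, a crystal of size $N$ has receded by $N (d/N)^{3/2}$ at distance $d$ from the facet. The first step therefore lies at distance of order $N^{1/3}$, which is the local roughness scale of a planar droplet. At this scale, the facet edge of the zero-temperature Ising crystal is described by the Airy process \cite{FS}. Ferrari, Pr\"ahofer and Spohn \cite{FPS} have argued that the Pokrovsky--Talapov law governs these fluctuations in general. Corollary \ref{corpt} confirms one side of their macroscopic premise.

\subsubsection{What is not proved}
We do not prove an upper bound on $G$, so only one half of the Pokrovsky--Talapov law is obtained. We do not treat interfaces with overhangs, such as those of the Ising and random cluster models themselves. Nor do we address the conjecture in \cite{H1} on planar droplets.

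\subsection{An overview of the folding procedure}
Take two surfaces on a torus, of slopes $s + mp$ and $s - mp$. Their difference rises by $2m$ as one travels around the torus in the direction associated with $p$. Wrap this difference onto a circle of circumference $2m$, and fold the circle onto the interval $[0,m]$. The folded function has non-contractible level curves at its middle height, and each curve carries a sign that the folding has erased.

Given the folded function and the sum of the two surfaces, these signs form a ferromagnetic Ising ring. They determine the winding of the difference. Zero winding, for which both surfaces have slope $s$, turns out to be at least as likely as winding $p$. This much says that $\sigma$ is convex.

The gain comes from topology. A given folded function has non-contractible level curves in only one direction. Pairs of slopes $s \pm mp$ and $s \pm mp'$, with $p$ and $p'$ not parallel, are thus accounted for by disjoint sets of pairs of slope $s$. The two directions cannot both be cheap, and this holds at every slope and on tori of every shape. Summation over slopes gives (\ref{eqpar}).

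The exchange of two surfaces across a level set of their difference is Sheffield's cluster swap \cite{Sh}. The independent orientation of non-contractible loops is familiar from double dimers and from loop models on the torus \cite{DSZ}. What we add is the comparison between different homotopy classes, and a form of the swap that tolerates crossing bonds and many-body terms.

\subsection{The structure of the paper}
Section \ref{sectools} collects tools. Section \ref{secfold} proves the inequality on the torus, Proposition \ref{propexcl}. Theorem \ref{thmma} is deduced in Section \ref{secma}, and Theorem \ref{thmsos} in Section \ref{secsos}. The corollaries are proved in Section \ref{seccor}.

\section{Notation and tools}\label{sectools}
A {\em box} is a set $x + [0,R]^2$ with $x \in \Z^2$, or its image in the torus $\R^2/\Lambda$. Its {\em vertices} are its lattice points. We consider only lattices $\Lambda$ whose non-zero vectors have sup-norm greater than $2R+2$. Positive constants $c$ and $C$ may change from line to line.

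For $s \in \cN \cap \Lambda^*$, the function $\lfloor s \cdot x \rfloor$ has slope $s$ and finite energy, so that $Z_\Lambda(s) > 0$. In a Lipschitz model, $U$ takes finitely many values, and so $f_\Lambda$ is bounded on $\cN \cap \Lambda^*$, uniformly in $\Lambda$.

\subsection{Correlation inequalities}
A function $w \geq 0$ on $\{-1,1\}^n$ is {\em log-supermodular} if $w(\eps)w(\eps') \leq w(\eps \vee \eps')w(\eps \wedge \eps')$. Products of such functions are log-supermodular. So are their sums over any set of coordinates, by the four functions theorem \cite{AD}.

In Section \ref{secsos} only, we use the discrete Pr\'ekopa--Leindler inequality of Klartag and Lehec, in the form of \cite[Theorem 1.2]{HKS}.

\begin{lemma}\label{lempl}
Suppose that $f,g,h,k:\Z^n \to [0,\infty)$ satisfy
$$f(x)g(y) \leq h\big(\lfloor \tfrac{x+y}{2} \rfloor\big)\,k\big(\lceil \tfrac{x+y}{2} \rceil\big)$$
for all $x,y$, with rounding in each coordinate. Then $\sum f \sum g \leq \sum h \sum k$.
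\end{lemma}

\subsection{Convex functions and curves on the torus}
We use three facts from Alexandrov's theory \cite{Gu}. A convex function $\sigma$ on an open planar set has a second-order expansion almost everywhere. The set function $A \mapsto |\partial\sigma(A)|$ is a measure whose absolutely continuous part has density $\det D^2\sigma$. The set of vectors lying in $\partial\sigma(s)$ for more than one $s$ is null.

A non-zero vector $p \in \Lambda^*$ is {\em primitive} if it is not a multiple of a shorter vector of $\Lambda^*$. Consider finitely many disjoint simple closed curves on $\R^2/\Lambda$. The non-contractible ones among them are parallel, and they cut the torus into cyclically ordered annuli. There is a primitive $p \in \Lambda^*$ such that a closed path in the class $\lambda \in \Lambda$ crosses each of these curves, algebraically, $\pm p \cdot \lambda$ times. It crosses a contractible curve zero times.

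\subsection{Existence of the surface tension}
Let ${\rm per}(\Lambda)$ be the least perimeter of a fundamental parallelogram of $\Lambda$.

\begin{lemma}\label{lemglue}
In a $K$-Lipschitz model, if $\Lambda' \subseteq \Lambda$ and $s \in \cN \cap \Lambda^*$, then
\begin{equation}\label{eqglue}
f_{\Lambda'}(s) \leq f_\Lambda(s) + C(R)\, \frac{{\rm per}(\Lambda)}{|\Lambda|} \log (K+1).
\end{equation}
For dyadic rational $s \in \cN$ and a dyadic lattice $\Lambda$, the limit $\lim_j f_{2^j\Lambda}(s)$ exists and does not depend on $\Lambda$.
\end{lemma}
\noindent{\bf Proof.} Tile the plane by the $\Lambda$-translates of a fundamental parallelogram of least perimeter. Let $\mathcal B$ be the set of lattice points within distance $2R+2$ of the tile boundaries. This set is connected, contains $0$, and has at most $C\,{\rm per}(\Lambda)$ points modulo $\Lambda$.

The restriction of $\phi$ to $\mathcal B$ is determined by its nearest-neighbour increments. Some restriction $\psi$ therefore contributes at least $(K+1)^{-C\,{\rm per}(\Lambda)} Z_\Lambda(s)$ to $Z_\Lambda(s)$. Given $\psi$, distinct tiles do not interact. Filling in each tile modulo $\Lambda'$ separately, we see that $Z_{\Lambda'}(s)$ is at least this contribution raised to the power $|\Lambda'|/|\Lambda|$. This is (\ref{eqglue}).

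The error term in (\ref{eqglue}) tends to zero along $2^j\Lambda$, so that $\limsup_j f_{2^j\Lambda}(s) \leq \liminf_j f_{2^j\Lambda}(s)$. If $\tilde\Lambda$ is another dyadic lattice, then each $2^j\Lambda$ contains $2^{j'}\tilde\Lambda$ for large $j'$, and conversely. The two limits thus coincide. \qed

\section{From folding to an exclusion inequality: Proposition \ref{propexcl}}\label{secfold}

\begin{prop}\label{propexcl}
Consider a $K$-Lipschitz model of range $R$, and an integer $m \geq 8KR$. Let $s \in \Lambda^*$, and let $\mathcal P$ be a set of primitive vectors of $\Lambda^*$, no two of which are parallel. Then
$$
\sum_{p \in \mathcal P} Z_\Lambda(s + mp)\, Z_\Lambda(s - mp) \leq Z_\Lambda(s)^2.
$$
\end{prop}
\noindent{\bf Proof.} Set $\kappa = 2KR$, so that $m \geq 4\kappa$ and $\kappa \geq 2K$.

\medskip\noindent{\bf Wrapping the difference.}
For $w \in \Lambda^*$, consider pairs $(\phi,\phi')$ of finite energy and of slopes $s + mw$ and $s - mw$. We identify two pairs if they differ by a constant vector in the group generated by $(1,1)$ and $(m,-m)$. This group has index $2m$ in $\Z^2$, so that the total weight of the pairs is
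\begin{equation}\label{eqtotal}
2m\, Z_\Lambda(s+mw)\, Z_\Lambda(s-mw).
\end{equation}
Set $S = \phi + \phi'$, $g = \phi - \phi'$ and $\gamma = g \bmod 2m$. Then $S$ has slope $2s$ and is defined up to an even constant, while $\gamma$ is a map $\Z^2/\Lambda \to \Z/2m\Z$. We have $\gamma \equiv S \bmod 2$. Along a nearest-neighbour edge, $g$ changes by at most $K$.

Conversely, take $S$ of slope $2s$ and a map $\gamma \equiv S \bmod 2$ that moves by at most $K$ on the circle $\Z/2m\Z$ along each edge. Since $4K < 2m$, these increments sum to zero around each unit square. So $\gamma$ lifts to a function $g:\Z^2 \to \Z$ with the same increments, unique up to $2m\Z$. The lift has slope $2mw$ for some $w \in \Lambda^*$, which we call the {\em winding} of $\gamma$. We recover the pair as $\big(\frac{S+g}{2},\frac{S-g}{2}\big)$. Hence (\ref{eqtotal}) is the total weight of those $(S,\gamma)$ whose winding is $w$.

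\medskip\noindent{\bf Folding.}
Write $\gamma(x) = \eps(x)a(x)$ with $a(x) \in \{0,\ldots,m\}$ and $\eps(x) \in \{-1,1\}$. If $a(x) \in \{0,m\}$, we permit both signs. This overcounts by a factor that depends only on $a$.

Fix $(S,a)$ such that some $\eps$ has positive weight, and let $\nu$ be the law on $\eps$ that is proportional to the weight. It suffices to prove that
\begin{equation}\label{eqcond}
\sum_{p \in \mathcal P} \nu(w = p) \leq \nu(w = 0),
\end{equation}
for the proposition then follows by summing over $(S,a)$. Note that $a$ changes by at most $K$ along an edge, and so oscillates by at most $\kappa$ on a box.

\medskip\noindent{\bf The signs are ferromagnetic.}
If $x$ and $y$ are neighbours of opposite sign, the distance from $\gamma(x)$ to $\gamma(y)$ on the circle is
\begin{equation}\label{eqopp}
\min\big\{ a(x) + a(y),\; 2m - a(x) - a(y) \big\}.
\end{equation}
Call a box {\em low} if $a \leq m/2$ at one of its vertices, and {\em high} otherwise. On a low box, the second entry in (\ref{eqopp}) is at least $m - 2\kappa > K$. On a high box, the first entry exceeds $K$. Define a lift of $\gamma$ on the vertices of the box by
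$$
g_\eps = \eps a \quad \text{(low box)}, \qquad g_\eps = m - \eps(m-a) \quad \text{(high box)}.
$$
By the preceding remarks, $g_\eps$ has increments of size at most $K$ on the box if and only if $\gamma$ does. The energy of the box is therefore
\begin{equation}\label{eqbox}
U\Big( \frac{S + g_\eps}{2} \Big) + U\Big( \frac{S - g_\eps}{2} \Big)
\end{equation}
for every $\eps$, the value being infinite when $\gamma$ has a larger increment.

In each of the two terms, the coordinate at $x$ of the argument depends only on $\eps(x)$. It is non-decreasing in $\eps(x)$ for every $x$, or non-increasing for every $x$. Thus (\ref{eqbox}) is submodular in $\eps$. Replacing $\eps$ by $-\eps$ exchanges the two arguments, up to additive constants $\pm m$ on a high box. So (\ref{eqbox}) is also even in $\eps$.

\medskip\noindent{\bf The level curves determine the winding.}
Divide each unit square by a diagonal, and extend $a$ linearly to each triangle. Let $h = \lfloor m/2 \rfloor + 1/2$. The set $\{ a = h \}$ is a disjoint union of simple closed curves that avoid the lattice points.

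If a box meets one of these curves, then $|a - h| \leq \kappa$ on it. The quantity (\ref{eqopp}) is then at least $m - 1 - 2\kappa > K$. Hence, $\nu$-almost surely, $\eps$ is constant on the box. Two intersecting boxes share a vertex, and so all of the boxes meeting a given curve have the same sign. We call this the sign of the curve.

Let $\Gamma_1,\ldots,\Gamma_n$ be the non-contractible curves in cyclic order, and let $\eps_1,\ldots,\eps_n$ be their signs. Let $A_i$ be the open annulus between $\Gamma_i$ and $\Gamma_{i+1}$, with indices taken modulo $n$. Removing from $A_i$ the closed discs bounded by contractible curves leaves a connected set, on which $a - h$ has constant sign. This sign changes across each $\Gamma_i$. Thus $n$ is even, and the direction in which $a$ increases across $\Gamma_i$ alternates with $i$.

Follow a lattice path from $0$ to $\lambda \in \Lambda$. The lift $g$ increases by $2m\, w\cdot\lambda$, and so crosses the set $\{h,-h\} + 2m\Z$ algebraically $2w \cdot \lambda$ times. An edge of the path makes such a crossing precisely when it crosses a level curve of $a$. The crossing is upwards if $a$ increases and the curve has sign $+1$, or if $a$ decreases and the curve has sign $-1$. Otherwise it is downwards. Contractible curves make no net contribution. We find that $w = 0$ if $n = 0$, and that otherwise
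\begin{equation}\label{eqwind}
w = \frac{q}{2} \sum_{i=1}^n (-1)^i \eps_i,
\end{equation}
where $q \in \Lambda^*$ is a primitive vector that depends only on $a$. If $n = 0$, then (\ref{eqcond}) is clear. We assume henceforth that $n \geq 2$.

\medskip\noindent{\bf The signs of the curves form an Ising ring.}
A box that meets some $\Gamma_i$ has constant sign, and its energy does not depend on that sign. Every other box lies in one of the annuli.

For $\alpha,\alpha' \in \{-1,1\}$, let $\psi_i(\alpha,\alpha')$ be the sum, over the signs of the vertices in $A_i$, of the weight of the boxes contained in $A_i$, subject to three constraints:
\begin{itemize}
\item a vertex of $A_i$ in a box that meets $\Gamma_i$ has sign $\alpha$;
\item a vertex of $A_i$ in a box that meets $\Gamma_{i+1}$ has sign $\alpha'$;
\item if some box meets both of these curves, then $\alpha = \alpha'$.
\end{itemize}
A box is connected, so the curves $\Gamma_i$ that it meets form a cyclic interval. If there are any, each of its vertices lies in an annulus adjacent to one of them. The constraints, taken over all $i$ with $(\alpha,\alpha') = (\eps_i,\eps_{i+1})$, therefore say exactly that every box meeting $\Gamma_i$ has constant sign $\eps_i$. It follows that
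$$
\nu(\eps_1,\ldots,\eps_n) \propto \prod_{i=1}^n \psi_i(\eps_i,\eps_{i+1}).
$$
The weights (\ref{eqbox}) and the indicators of the constraints are log-supermodular and even. The same is thus true of $\psi_i$, whence $\psi_i(1,-1) = \psi_i(-1,1) \leq \psi_i(1,1) = \psi_i(-1,-1)$. That is,
$$
\psi_i(\alpha,\alpha') = b_i + b_i'\, \mathbf 1\{\alpha = \alpha'\}, \qquad b_i, b_i' \geq 0.
$$

\medskip\noindent{\bf Conclusion by comparison of the windings.}
On expanding the product, we see that $(\eps_1,\ldots,\eps_n)$ may be sampled as follows. Choose a random partition of $\Z/n\Z$ into cyclic intervals, and give each interval an independent uniform sign.

In (\ref{eqwind}), an interval of even length contributes zero. An interval of odd length contributes $q/2$ times a uniform sign. The number $N$ of odd intervals is even, because $n$ is. Given the partition, then, $w = \frac q2 (\eta_1 + \cdots + \eta_N)$, where the $\eta_j$ are independent uniform signs.

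In particular, $w$ is an integer multiple of $q$, so that at most one $p \in \mathcal P$ is a possible value, and this $p$ is $\pm q$. Its conditional probability is $2^{-N}\binom{N}{N/2+1}$. This is at most $2^{-N}\binom{N}{N/2}$, the conditional probability that $w = 0$. We have proved (\ref{eqcond}). \qed

\medskip\noindent{\bf Remark.} The proof does not use translation invariance. The local energy may vary arbitrarily from box to box on the torus, provided that the gradient bound is kept.

\section{The Monge--Amp\`ere inequality}\label{secma}
We consider a $K$-Lipschitz model, and first check that $\sigma$ is convex. Let $s$ and $u \neq 0$ be dyadic rational, with $s \pm u \in \cN$. For $\Lambda = 2^j\Z^2$ and $j$ large, $u = m_jp_j$, where $p_j \in \Lambda^*$ is primitive and $m_j \to \infty$. Proposition \ref{propexcl} gives $\sigma(s+u) + \sigma(s-u) \geq 2\sigma(s)$. Being bounded and midpoint convex on the dyadic rational points of $\cN$, the function $\sigma$ has a unique continuous convex extension to $\cN$.

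\medskip\noindent{\bf Proof of Theorem \ref{thmma}.} Set $m = 8KR$.

\medskip\noindent{\bf The inequality on a torus.}
Let $\Lambda$ be dyadic, let $(u,v)$ be a basis of $\Lambda^*$, and let $s \in \Lambda^*$ and $M \in \mathbb N$. Suppose that the parallelogram
$$
P = \big\{ s + m(xu + yv): |x|,|y| \leq M \big\}
$$
is contained in $\cN$. Its area is $|P| = 4M^2m^2/|\Lambda|$. For integers $|x|,|y| \leq M$, put
$$
\Phi(x,y) = |\Lambda|\, (f_\Lambda - \ell)\big(s + m(xu+yv)\big).
$$
Let $\delta_1$ and $\delta_2$ be the centred second differences of $\Phi$ in $x$ and $y$. Proposition \ref{propexcl} with a single vector shows that each is non-negative wherever it is defined. With $\mathcal P = \{u,v\}$, it shows that $e^{-\delta_1} + e^{-\delta_2} \leq 1$ at interior points. Hence $\delta_1 + \delta_2 \geq 2\log 2$.

The function $\Phi(x,y) - \frac{\log 2}{2}(x^2+y^2)$ is thus discretely subharmonic. By the maximum principle, $\Phi \geq \Phi(0,0) + \frac{\log 2}{2}M^2$ at some boundary point of the square. Since $\Phi$ is convex along each side, the same bound holds at a corner. That is,
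\begin{equation}\label{eqfinite}
\max_{\text{corners of } P} (f_\Lambda - \ell) - (f_\Lambda - \ell)(s) \geq \frac{\log 2}{8m^2}\,|P| = c_*|P|.
\end{equation}

\medskip\noindent{\bf Passage to the limit.}
Replace $(\Lambda,u,v,M)$ by $(2^j\Lambda,2^{-j}u,2^{-j}v,2^jM)$. This leaves $P$ unchanged. Only five values of the free energy appear in (\ref{eqfinite}), so that Lemma \ref{lemglue} yields (\ref{eqpar}) for $P$.

The parallelograms so obtained are dense among all parallelograms in $\cN$. Indeed, ${\rm SL}_2(\Z[1/2])$ is dense in ${\rm SL}_2(\R)$, because the latter is generated by elementary matrices. If $(u_0,v_0)$ are the columns of a matrix in ${\rm SL}_2(\Z[1/2])$, then $(2^{-j}u_0,2^{-j}v_0)$ is, for large $j$, a basis of the dual of a dyadic lattice. Any given dyadic rational centre lies in this dual once $j$ is large, and the factors $Mm2^{-j}$ approximate any positive number. Continuity of $\sigma$ now gives (\ref{eqpar}) in general.

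\medskip\noindent{\bf The Hessian.}
Suppose that $\sigma$ has a second-order expansion at $s$, and let $\alpha$ and $\alpha'$ be the eigenvalues of the Hessian. Apply (\ref{eqpar}), with $\ell$ the tangent plane, to the rectangle centred at $s$ that has half-sides $tx$ and $ty$ along the eigenvectors. Letting $t \downarrow 0$, we obtain $\frac12(\alpha x^2 + \alpha' y^2) \geq 4c_*xy$ for all $x,y>0$. Hence $\alpha\alpha' \geq 16c_*^2$. Finally, $|\partial\sigma(A)| \geq \int_A \det D^2\sigma \geq 16c_*^2|A|$. \qed

\section{Unbounded gradients}\label{secsos}
We now consider a convex pair model. Its {\em truncation at $K$} is formed by setting $V_{e_1}(t) = V_{e_2}(t) = \infty$ for $|t| > K$. For large $K$, this is a $2K$-Lipschitz model, and its set of slopes contains any given compact subset of $\cN$. We write $\sigma_K$ for its surface tension. For $n$ a power of two, let $f_n$ and $f_{n,K}$ be the free energies of the original and truncated models with $\Lambda = n\Z^2$.

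Fix a compact convex set $\cK' \subset \cN$ whose interior contains $\cK$. Constants in this section depend on the model and on $\cK'$.

\begin{lemma}\label{lemtail}
Let $\Lambda = n\Z^2$ and $s \in \cK' \cap \Lambda^*$. Under the Gibbs measure with partition function $Z_\Lambda(s)$, each nearest-neighbour increment $X$ satisfies $\mathbb P(|X| > t) \leq Ce^{-ct}$.
\end{lemma}
\noindent{\bf Proof.} Write $H$ for the energy. The configuration $\lfloor s\cdot x\rfloor$ shows that $Z_\Lambda(s) \geq e^{-Cn^2}$. Convexity gives $V_{e_i}(t) \geq c|t| - C$. By retaining only the edges of a spanning tree, we obtain $\sum_\phi e^{-H(\phi)/2} \leq e^{Cn^2}$. Thus $\mathbb E\, e^{H/2} \leq e^{Cn^2}$, and so $\mathbb E H \leq Cn^2$ by Jensen's inequality. Translation invariance of the gradients yields $\mathbb E|X| \leq C$.

Given $\phi$ and $\phi'$ of slope $s$, the functions $\lfloor \frac{\phi+\phi'}{2}\rfloor$ and $\lceil \frac{\phi+\phi'}{2}\rceil$ also have slope $s$. Across any bond, their two increments have the same sum as those of $\phi$ and $\phi'$, and differ by at most one. By convexity, their total energy is at most $H(\phi) + H(\phi')$. Lemma \ref{lempl} now shows that the mass function $\pi$ of $X = \phi(e_i)$ satisfies $\pi(t)\pi(t') \leq \pi(\lfloor \frac{t+t'}{2}\rfloor)\pi(\lceil \frac{t+t'}{2}\rceil)$. It is therefore log-concave, and its support is an interval.

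Since $\mathbb E|X| \leq C$, we have $\pi(t_0) \geq c$ for some $|t_0| \leq 2C$, while $\pi(t) \leq C/|t|$ for all $t \neq 0$. Log-concavity then forces uniform exponential decay. \qed

\medskip
The next lemma is a version, for gradient models, of Ruozzi's inequality for graph covers \cite{Ru}.

\begin{lemma}\label{lemcover}
For the truncation at $K$, if $\Lambda' \subset \Lambda$ has index two and $s \in \Lambda^*$, then $Z_{\Lambda'}(s) \leq (4K+1)\,|\Lambda|\, Z_\Lambda(s)^2$.
\end{lemma}
\noindent{\bf Proof.} Fix $\lambda \in \Lambda\setminus\Lambda'$. For $\phi$ of slope $s$ with respect to $\Lambda'$, set $\phi'(x) = \phi(x+\lambda) - s\cdot\lambda$, $S = \phi + \phi'$ and $g = \phi - \phi'$. Then $S$ has slope $2s$ with respect to $\Lambda$, and $g(x+\lambda) = -g(x)$. In particular, $\min|g| \leq 2K$. The energy of $\phi$ modulo $\Lambda'$ equals that of the pair $(\phi,\phi')$ modulo $\Lambda$.

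Write $g = \eps a$ with $a = |g|$, permitting both signs where $a = 0$. Given $(S,a)$, convexity shows that the weight of a bond $(x,x+r)$ has the form $b + b'\,\mathbf 1\{\eps(x) = \eps(x+r)\}$ with $b,b' \geq 0$. Expand the product over the bonds modulo $\Lambda$. Each term specifies a set of bonds on $\Z^2/\Lambda$ across which signs must agree.

Each cluster of this set admits at most two sign assignments with $\eps(x+\lambda) = -\eps(x)$, and exactly two with $\eps(x+\lambda) = \eps(x)$. Hence $Z_{\Lambda'}(s)$ is at most the total weight of pairs of slope $s$ with respect to $\Lambda$ that satisfy $\min|\phi - \phi'| \leq 2K$, taken modulo $(1,1)$. For given gradients of $\phi$ and $\phi'$, this condition allows at most $(4K+1)|\Lambda|$ relative heights. \qed

\begin{lemma}\label{lemtrunc}
The surface tension $\sigma$ of Definition \ref{defsigma} exists and is convex. For large $K$, we have $|\sigma_K - \sigma| \leq Ce^{-cK}$ on $\cK$.
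\end{lemma}
\noindent{\bf Proof.} Let $s \in \cK' \cap n^{-1}\Z^2$. By iterating Lemma \ref{lemcover}, we find that $\sigma_K(s) \geq f_{n,K}(s) - Cn^{-2}\log(Kn)$. By Lemma \ref{lemglue}, $\sigma_K(s) \leq f_{n,K}(s) + Cn^{-1}\log K$.

By Lemma \ref{lemtail}, there is $C_1$ such that, if $K \geq C_1\log n$, all nearest-neighbour increments are at most $K$ in size with probability at least $1/2$. In this case, $0 \leq f_{n,K}(s) - f_n(s) \leq n^{-2}\log 2$. Thus
\begin{equation}\label{eqcompare}
|\sigma_K(s) - f_n(s)| \leq Cn^{-1}\log K \qquad \text{for } K \geq C_1\log n.
\end{equation}

The functions $\sigma_K$ are convex, and they are uniformly bounded on $\cK'$ by the estimates that begin the proof of Lemma \ref{lemtail}. They are therefore uniformly Lipschitz on a neighbourhood of $\cK$. Take $n$ to be the largest power of two with $C_1\log n \leq K$, and apply (\ref{eqcompare}) both to $K$ and to any $K' \in [K,2K]$. We obtain $|\sigma_K - \sigma_{K'}| \leq Ce^{-cK}$ on $\cK$. Hence $\sigma_K$ converges to a convex function at the stated rate. Taking $K = \lceil C_1\log n\rceil$ in (\ref{eqcompare}) identifies this function with $\lim_n f_n$ at dyadic rational slopes. \qed

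\medskip\noindent{\bf Proof of Theorem \ref{thmsos}.}
By Theorem \ref{thmma} for the truncated model, and by Lemma \ref{lemtrunc}, the left-hand side is at least $cK^{-2}|P| - Ce^{-cK}$ for all large $K$. Choose $K = \lceil C_2\log(1/|P|)\rceil$ with $C_2$ large. \qed

\section{The shape of the crystal}\label{seccor}

\noindent{\bf Proof of Corollary \ref{corgauss}.}
The values of $\partial F$ lie in the closure of $\cN$, whose boundary is null. For $s \in \cN$, we have $s \in \partial F(E)$ if and only if $E \in \partial\sigma(s)$. Let $A'$ be the set of points of $\partial F(A) \cap \cN$ at which $\sigma$ is differentiable. Then $|A'| = |\partial F(A)|$ and $\partial\sigma(A') \subseteq A$. Theorem \ref{thmma} gives $|A| \geq 16c_*^2|\partial F(A)|$.

The Gauss curvature measure of a part of the graph of $F$ is the spherical area of its set of normals. This is at most the area of its set of slopes, which proves the bound on the density.

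Only countably many slopes have a facet of positive area. Apply Theorem \ref{thmma} to the set of all other slopes. Its image under $\partial\sigma$ meets the facets in a null set, and this gives the last assertion. \qed

\medskip\noindent{\bf Proof of Corollary \ref{corpt}.}
For $E \in W$, the function
$$
\sigma_E(u) = \sigma(s+u) - \sigma(s) - E\cdot u = G(u) + T(u) - E\cdot u
$$
is convex and non-negative. By Theorems \ref{thmma} and \ref{thmsos}, there is $c_1 > 0$, equal to $c_*$ in the Lipschitz case, such that
\begin{equation}\label{eqsection}
\max_P \sigma_E \geq c_1|P|/L(t)
\end{equation}
whenever $t$ is small and $P$ is a parallelogram within distance $2t$ of the origin with $|P| \geq t^4$. We abbreviate $L(t)$ to $L$.

\medskip\noindent{\bf Derivation of (\ref{eqptmax}).}
Divide the unit circle into $N \geq 8$ equal open arcs. For one of these arcs, the part of $\partial W$ with outer normals in the arc has length at most ${\rm per}(W)/N$. Let $\theta_0$ be the midpoint of this arc, and let $E \in W$ attain $T(\theta_0)$. If $\theta$ is in the arc and $E' \in W$ attains $T(\theta)$, then
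$$
T(\theta) - E\cdot\theta = (E'-E)\cdot\theta \leq (E'-E)\cdot(\theta - \theta_0) \leq \pi\,{\rm per}(W)N^{-2}.
$$
The corresponding sector of radius $t$ contains a parallelogram of area $ct^2/N$. By (\ref{eqsection}),
$$
\max_{|u|\leq t} G(u) \geq \frac{c\,c_1t^2}{NL} - \frac{\pi t\,{\rm per}(W)}{N^2}.
$$
Take $N = \lceil 8 + C\,{\rm per}(W)L/t\rceil$, with $C$ so large that the second term is at most half of the first. The parallelogram then has area at least $t^4$ for small $t$, and (\ref{eqptmax}) follows.

\medskip\noindent{\bf Derivation of (\ref{eqptae}).}
Suppose that (\ref{eqptae}) fails with $c = c_1^2/32$ on a set of positive measure. By passing to a countable decomposition, we find positive numbers $b,b',t_0$ with $bb' < c_1^2/32$, and a set $A$ of directions of positive measure, such that
$$
\rho(\theta) < b' \quad \text{and} \quad G(t\theta) \leq b\,t^3/L(t)^2 \qquad \text{for } \theta \in A,\ t \leq t_0.
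$$
Let $\theta \in A$ be a point of density of $A$, and let $E = \nabla T(\theta) \in W$. Set $\lambda = \sqrt{b/(2b')}$. For small $t$, there exist $y_+$ and $y_-$, with $y_+$ and $-y_-$ in $[\lambda t/L, 2\lambda t/L]$, such that the directions of $\theta + y_\pm\theta^\perp$ lie in $A$.

Consider the triangle with vertices $0$ and $t(\theta + y_\pm\theta^\perp)$. The second-order expansion of $T$ shows that, at these vertices,
$$
\sigma_E \leq \big(b + 2b'\lambda^2 + o(1)\big)\,t^3/L^2 = \big(2b + o(1)\big)\,t^3/L^2.
$$
By convexity, this bound holds throughout the triangle. The triangle has area at least $\lambda t^3/L$, and it contains a parallelogram of half its area. So (\ref{eqsection}) yields $2b \geq c_1\lambda/2$. That is, $bb' \geq c_1^2/32$, a contradiction. \qed

\medskip\noindent{\bf Proof of Corollary \ref{corstrict}.}
We follow the classical argument of Heinz \cite{He}. Choose coordinates $(x,y)$ in which $s$ and $s'$ are $(\pm 2l,0)$. Subtract from $\sigma$ a supporting plane at the origin, and let $h$ denote the left-hand side in the corollary. There are $\delta,M > 0$, depending only on the model and $\cK$, such that the resulting function is $M$-Lipschitz on $[-2l,2l]\times[-\delta,\delta]$. It lies between $0$ and $h + M|y|$ there.

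By convexity in $x$, we have $\int_{-l}^l \sigma_{xx}\,dx \leq 2(h + My)/l$ for almost every $y \in (0,\delta)$. By Theorem \ref{thmma}, $\sigma_{xx}\sigma_{yy} \geq c_0 := 16c_*^2$ almost everywhere. The Cauchy--Schwarz inequality gives
$$
\int_{-l}^l \sigma_{yy}\,dx \geq \frac{2c_0l^3}{h+My}.
$$
Now integrate over $y \in (0,\delta)$. The left-hand side is at most $4Ml$, by convexity in $y$. Hence $\log(1 + M\delta/h) \leq 2M^2/(c_0l^2)$. Since $l$ is bounded, this is the assertion. \qed

\begin{thebibliography}{99}
\bibitem{AD} R. Ahlswede and D. E. Daykin. An inequality for the weights of two families of sets, their unions and intersections. {\em Z. Wahrsch. Verw. Gebiete} 43 (1978).
\bibitem{AAY} Y. Akutsu, N. Akutsu and T. Yamamoto. Universal jump of Gaussian curvature at the facet edge of a crystal. {\em Phys. Rev. Lett.} 61 (1988).
\bibitem{An} A. F. Andreev. Faceting phase transitions of crystals. {\em Sov. Phys. JETP} 53 (1981).
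\bibitem{CIV} M. Campanino, D. Ioffe and Y. Velenik. Fluctuation theory of connectivities for subcritical random cluster models. {\em Ann. Probab.} 36 (2008).
\bibitem{DGI} J.-D. Deuschel, G. Giacomin and D. Ioffe. Large deviations and concentration properties for $\nabla\varphi$ interface models. {\em Probab. Theory Related Fields} 117 (2000).
\bibitem{DSZ} P. Di Francesco, H. Saleur and J.-B. Zuber. Relations between the Coulomb gas picture and conformal invariance of two-dimensional critical models. {\em J. Stat. Phys.} 49 (1987).
\bibitem{DKKMT} H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu and T. Tikhonovskaia. On the six-vertex model's free energy. {\em Comm. Math. Phys.} 395 (2022).
\bibitem{FPS} P. L. Ferrari, M. Pr\"ahofer and H. Spohn. Fluctuations of an atomic ledge bordering a crystalline facet. {\em Phys. Rev. E} 69 (2004).
\bibitem{FS} P. L. Ferrari and H. Spohn. Step fluctuations for a faceted crystal. {\em J. Stat. Phys.} 113 (2003).
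\bibitem{GM} E. E. Gruber and W. W. Mullins. On the theory of anisotropy of crystalline surface tension. {\em J. Phys. Chem. Solids} 28 (1967).
\bibitem{Gu} C. E. Guti\'errez. {\em The Monge--Amp\`ere Equation.} Birkh\"auser, 2001.
\bibitem{HKS} D. Halikias, B. Klartag and B. A. Slomka. Discrete variants of Brunn--Minkowski type inequalities. arXiv:1911.04392.
\bibitem{H1} A. Hammond. Phase separation in random cluster models I: uniform upper bounds on local deviation. arXiv:1001.1527.
\bibitem{H2} A. Hammond. Phase separation in random cluster models II: the droplet at equilibrium, and local deviation lower bounds. arXiv:1001.1528.
\bibitem{He} E. Heinz. \"Uber die Differentialungleichung $0 < \alpha \leq rt - s^2 \leq \beta < \infty$. {\em Math. Z.} 72 (1959).
\bibitem{KO} R. Kenyon and A. Okounkov. Limit shapes and the complex Burgers equation. {\em Acta Math.} 199 (2007).
\bibitem{KOS} R. Kenyon, A. Okounkov and S. Sheffield. Dimers and amoebae. {\em Ann. of Math.} 163 (2006).
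\bibitem{LT} P. Lammers and M. Tassy. Macroscopic behavior of Lipschitz random surfaces. {\em Probab. Math. Phys.} 5 (2024).
\bibitem{LL1} B. Laslier and E. Lubetzky. Tilted Solid-On-Solid is liquid: scaling limit of SOS with a potential on a slope. arXiv:2409.08745.
\bibitem{LL2} B. Laslier and E. Lubetzky. GFF for 3D Ising interfaces in three moves of Tetris. arXiv:2611.16943.
\bibitem{MS} S. Miracle-Sol\'e. Surface tension, step free energy, and facets in the equilibrium crystal. {\em J. Stat. Phys.} 79 (1995).
\bibitem{PT} V. L. Pokrovsky and A. L. Talapov. Ground state, spectrum, and phase diagram of two-dimensional incommensurate crystals. {\em Phys. Rev. Lett.} 42 (1979).
\bibitem{Ru} N. Ruozzi. The Bethe partition function of log-supermodular graphical models. {\em Advances in Neural Information Processing Systems} 25 (2012).
\bibitem{Sh} S. Sheffield. Random surfaces. {\em Ast\'erisque} 304 (2005).
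\end{thebibliography}
\end{document}
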